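# Growth of Sobolev norms for the nonlinear Klein–Gordon equation on tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $u_{tt}-\Delta u+mu+u^3=0$ on an arbitrary flat torus of dimension at least two, with an arbitrary mass $m>0$. For every $s>2$ we construct smooth real solutions that are initially arbitrarily small in $H^s\times H^{s-1}$ and later arbitrarily large. Data of small size $\rho$ can be amplified by any prescribed factor within time $\rho^{-4s-7}$. The same holds for every odd analytic nonlinearity with a nonzero cubic term, including sine-Gordon. The proof uses a decomposition by frequency and amplitude resembling that of Bao, Dong and Zhao.

## 1. Introduction

Let $\mathbb T$ be a flat torus of dimension $d\ge2$ and let $m>0$. Let $f$ be odd and real analytic near $0$, with $f(u)=\lambda u^3+O(u^5)$ and $\lambda\ne0$. We study real solutions of
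$$u_{tt}-\Delta u+mu+f(u)=0,\qquad x\in\mathbb T. \tag{1}$$
Put $\omega_k=\sqrt{m+|k|^2}$ and
$$\|u[t]\|_s^2=\sum_k\big(\omega_k^{2s}|\hat u_k(t)|^2+\omega_k^{2s-2}|\partial_t\hat u_k(t)|^2\big).$$
For small solutions the energy controls $\|u[t]\|_1$. Growth of a higher norm means that energy moves to high frequencies. Whether this happens for Hamiltonian PDEs on compact domains is a problem put forward by Bourgain [5, 6].

### Previous results

For the cubic Schrödinger equation on the square two-torus, Colliander, Keel, Staffilani, Takaoka and Tao [10] constructed solutions that go from arbitrarily small to arbitrarily large in $H^s$, $s>1$. Guardia and Kaloshin [17] added time bounds. Giuliani and Guardia [14] treated certain irrational tori. Chen [7] recently constructed unbounded orbits on the square torus. Growth is also known for the half-wave equation [12, 8].

For wave and Klein–Gordon equations much less is known.

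* Bourgain [5] obtained growth for a wave equation with a spectrally modified Laplacian.
* Giuliani [13] obtained growth for $u_{tt}-u_{xx}+V_p*u+u^p=0$. The power $p$ and the potential $V_p$ depend on the prescribed smallness or growth.
* Giuliani, Guardia, Martin and Pasquali [15] constructed chaotic-like exchanges of energy within resonant quartets for the cubic wave equation on $\mathbb T^2$.
* Below the scaling-critical regularity there is short-time norm inflation by concentration [9]. This is an ill-posedness effect, and it cannot occur for uniformly small solutions.
* In the other direction, for almost every mass, lower norms of sufficiently smooth small solutions stay small for polynomially long times [4, 1]. The authors of [1] note that they do not know whether the top norm stays of order one. Polynomial upper bounds on high norms are proved in [11].

To my knowledge, the analogue of the theorem of [10] was not known for (1) on $\mathbb T^2$ or $\mathbb T^3$, for any mass and any $s>1$.

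### The result

**Theorem 1.** *Let $\mathbb T,m,f$ be as above, and let $s>2$, $K>1$, $\eta>0$.*

*(i) For every $\rho>0$ there are $T>0$ and a smooth real solution of (1) on $[0,T]\times\mathbb T$ with $|u|\le\eta$ and*
$$\|u[0]\|_s\le\rho,\qquad \|u[T]\|_s\ge K\rho .$$

*(ii) For all sufficiently small $\rho$, one can take $T\le\rho^{-4s-7}$.*

Since $K$ and $\rho$ are independent in (i), arbitrarily small data reach arbitrarily large norms. No mass and no torus is excluded.

By (ii), a bound $\|u[t]\|_s\le C\|u[0]\|_s$ for all small data and all $t\le\|u[0]\|_s^{-r}$ is false when $r\ge4s+7$. So on tori of dimension at least two, a stability theorem for such times must require a regularity that grows at least linearly with $r$.

Part (i) also holds for complex solutions of the massless equation $U_{tt}-\Delta U+|U|^2U=0$ on $(\mathbb R/2\pi\mathbb Z)^d$, $d\ge3$. Take $U=e^{ix_3}u(t,x_1,x_2)$, where $u$ solves (1) with $m=1$ and $f(u)=u^3$.

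The theorem does not cover $1<s\le2$, $d=1$, or real solutions with $m=0$. It does not produce a single unbounded orbit.

### The idea

Bao, Dong and Zhao [3] designed numerical integrators for oscillatory equations of Klein–Gordon type by splitting the solution according to frequency and amplitude. In their splitting the large waves have constant moduli, so they rotate with an amplitude-dependent frequency. The remainder keeps its own equation and starts from zero. It stays small because its main forcing is non-resonant.

We use a similar splitting with three levels:

* $b$: finitely many low modes $\ell_j$, of amplitude $\delta$;
* $y$: finitely many modes $p_j,q_j$ of frequency about $N$ and amplitude $\varepsilon\ll\delta$;
* $w$: a remainder that starts from zero.

The amplitude dependence of the frequencies of $b$ now serves as a tuning parameter. It makes the interactions
$$q_{j-1}+p_j\longrightarrow q_j+\ell_j\qquad(1\le j\le J)$$
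exactly resonant, although the linear frequencies need not have any such resonance. The high waves then fuse into one wave of frequency about $JN$. Where integration by parts controls the remainder in [3], we use a Birkhoff normal form (compare [2]).

For the Schrödinger equation, growth near one-dimensional solutions appears in [16]. Chen [7] drives triangles of high modes by harmonics of a one-dimensional solution, a geometry related to ours. Both works use the integrability of the one-dimensional equation and the resonant rectangles of $\mathbb Z^2$. We use neither.

## 2. Setting and normal form

The dual lattice of $\mathbb T$ contains a lattice $\mathcal L$ of rank two. Functions with spectrum in $\mathcal L$ are functions on a two-torus, and this class is invariant under (1). After a rotation and a dilation of $(t,x)$ we may assume
$$\mathcal L=\mathbb Ze+\mathbb Ze'\subset\mathbb R^2,\qquad e=(1,0),\quad e'_2>0 .$$
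The dilation multiplies $m$, $f$, norms and times by fixed constants. This is harmless, since we prove (ii) with an exponent smaller than $4s+7$. We identify $h\in\mathbb Z$ with $he$.

Set $a_k=\frac12(\hat u_k+i\omega_k^{-1}\partial_t\hat u_k)$ and $\|a\|_{h^\sigma}^2=\sum\omega_k^{2\sigma}|a_k|^2$. Then $u=\sum(a_ke^{ik\cdot x}+\bar a_ke^{-ik\cdot x})$ and $\|u[t]\|_s=2\|a(t)\|_{h^s}$. Equation (1) becomes
$$i\omega_k\dot a_k=\partial_{\bar a_k}H,\qquad H=H_2+\tfrac12\int F(u),\qquad H_2=\sum\omega_k^2|a_k|^2. \tag{2}$$
Here $F'=f$, $F(0)=0$, and the integral is normalized to total mass one. The nonlinearity is analytic near $0$ in $\ell^1$ and tame in each $h^\sigma$. Hence a smooth solution persists as long as its $\ell^1$ norm stays small.

Write $z^+=z$ and $z^-=\bar z$. The monomial $z_{k_1}^{\sigma_1}\cdots z_{k_q}^{\sigma_q}$ has *momentum* $\sum\sigma_ik_i$ and *divisor* $\sum\sigma_i\omega_{k_i}$. All monomials in our Hamiltonians have zero momentum and even degree.

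**Lemma 2.** *Fix an even $r\ge4$ and $\kappa>0$. There is a canonical transformation $\Phi$ near $0$ in $\ell^1(\mathcal L)$ such that $H\circ\Phi=H_2+Z+R$ and:*

1. *$Z$ is a real polynomial with bounded coefficients. Its monomials have degrees between $4$ and $r$, and divisors of modulus at most $\kappa$. Its quartic part consists of all such monomials of $\frac\lambda8\int u^4$.*
2. *$\|\partial_{\bar z}R\|_{\ell^1}\le C\|z\|_{\ell^1}^r$.*
3. *$\|\Phi^{\pm1}(z)-z\|_X\le C_X\|z\|_{\ell^1}^2\|z\|_X$ for $X=\ell^1$ and for $X=h^\sigma$, $\sigma\ge0$.*
4. *$\Phi^{\pm1}$ preserve the sequences supported in any given subgroup of $\mathcal L$.*

*Proof.* For a homogeneous polynomial $G$, let $|G|$ be the supremum of its symmetrized coefficients. The Poisson bracket is
$$\{G,G'\}=-i\sum_k\omega_k^{-1}(\partial_{z_k}G\,\partial_{\bar z_k}G'-\partial_{\bar z_k}G\,\partial_{z_k}G').$$
The contracted index is determined by momentum. So, for degrees $q$ and $q'$,
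$$|\{G,G'\}|\le Cqq'|G||G'|,\qquad \|\partial_{\bar z}G\|_{\ell^1}\le q2^q|G|\,\|z\|_{\ell^1}^{q-1}. \tag{3}$$
Call a real series $\sum_{q\ge4}G_q$ *admissible* if $|G_q|\le C^q$ for some $C$. The series $H-H_2$ is admissible.

Let $\chi$ be real and homogeneous of degree $p\ge4$, with $|\chi|<\infty$. By Young's inequality and $\omega_{k+k'}\le\omega_k+\omega_{k'}$, its vector field has $X$-norm at most $C_X\|z\|_{\ell^1}^{p-2}\|z\|_X$. Its time-one flow therefore satisfies properties 3 and 4. By (3),
$$\frac1{n!}\,|\mathrm{ad}_\chi^nG_q|\le(Cp^2|\chi|)^n\,2^{q+n}|G_q|,$$
and this term has degree at least $q+n$. So composition with the flow preserves admissibility.

Bracketing $H_2$ with a monomial multiplies it by $i$ times its divisor. For $p=4,6,\dots,r$ in turn, choose $\chi$ so that $\{H_2,\chi\}$ cancels the monomials of degree $p$ whose divisor exceeds $\kappa$ in modulus. Then $|\chi|$ and $|\{H_2,\chi\}|$ are finite. The new Hamiltonian is $H_2$ plus an admissible series, and terms of degree less than $p$ are unchanged. At the end, let $R$ be the part of degree greater than $r$. Property 2 follows from (3). ∎

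In $\frac\lambda8\int u^4$, a monomial with four different factors has coefficient $3\lambda$. This includes $|z_k|^2|z_{k'}|^2$ with $k\neq k'$. The monomial $|z_k|^4$ has coefficient $3\lambda/4$.

## 3. The model system

Given $g_1,\dots,g_J>0$, and with $g_0=g_{J+1}=0$, consider
$$x_j'=g_jP_jx_{j-1}-g_{j+1}\bar P_{j+1}x_{j+1}\quad(0\le j\le J),\qquad P_j'=-g_j\bar x_{j-1}x_j\quad(1\le j\le J). \tag{4}$$
The initial data are $x_0=P_1=\dots=P_J=1$ and $x_1=\dots=x_J=0$. The solution is real. Differentiation shows that
$$\sum_jx_j^2=1,\qquad P_j^2=\sum_{i<j}x_i^2,\qquad x_0=P_1 .$$
In particular all components are bounded by $1$.

**Lemma 3.** *For every $J\geq1$ there are $g_1,\dots,g_J>0$ and $\tau_*>0$ such that $x_J(\tau_*)>1/2$.*

*Proof.* For $J=1$ we have $x_1=\tanh(g_1\tau)$. For $J>1$, choose $g_2,\dots,g_J$ and $\tau_*$ by induction for the shorter chain with variables $x_1,\dots,x_J,P_2,\dots,P_J$. In that chain $x_1=P_2$.

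In the full chain $P_2^2=x_0^2+x_1^2$. Hence $|P_2'|\le g_2|P_2|$, and so $P_2\ge e^{-g_2\tau}$. The ratio $\phi=x_1/P_2$ satisfies
$$\phi'=(1-\phi^2)(g_1P_2-g_2x_2),\qquad\phi(0)=0 .$$
Thus $1\ge\phi(\tau)\ge\tanh\big((g_1e^{-g_2\tau_*}-g_2)\tau\big)$ on $[0,\tau_*]$. So $\phi\to1$ in $L^1(0,\tau_*)$ as $g_1\to\infty$.

The variables $x_j,P_j$ with $j\ge2$ solve the equations of the shorter chain, with $x_1=\phi P_2$ in place of $x_1=P_2$. By Gronwall's inequality they converge to its solution. A large $g_1$ therefore works. ∎

## 4. Choice of the modes

Fix $J\geq 1$, an even $r\ge4$ and $\gamma\in(0,\frac14)$. Take $g_j$ and $\tau_*$ from Lemma 3, and set
$$n_j=j+4,\qquad\theta_j=g_j^2n_{j-1}n_j,\qquad r_*=(2J+7)(r+2).$$

### The low modes

**Lemma 4.** *There is a set $S=\{\ell_1<\dots<\ell_J\}$ of positive integers with the following properties. Put $\nu_j=\omega_{\ell_j}$. For all $\alpha\in\mathbb Z^J$ with $|\alpha|_1\le r_*$ and all $h,h'\in\mathbb Z$:*

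*(a) if $\alpha\cdot\ell=0$, then $\alpha=0$;*

*(b) if $\alpha\cdot\ell=h$ and $\alpha\cdot\nu=\omega_h$, then $h\in S$;*

*(c) if $\alpha\cdot\ell=h+h'$ and $\alpha\cdot\nu=\omega_h+\omega_{h'}$, then $h\in S$ or $h'\in S$.*

*Proof.* Let $X(h)=(\omega_h+h)/\sqrt m$, so that $1/X(h)=(\omega_h-h)/\sqrt m$. The set $X(\mathbb Z)$ has no accumulation point in $(0,\infty)$. Put $X_j=X(\ell_j)$, $Y=X(h)$, $Y'=X(h')$ and $\Sigma_\pm=\sum\alpha_jX_j^{\pm1}$. The hypothesis of (b) reads $\Sigma_\pm=Y^{\pm1}$. That of (c) reads $\Sigma_\pm=Y^{\pm1}+Y'^{\pm1}$.

Call $\ell\in\mathbb N$ *good* if $\sqrt{n^2-4}\,\omega_\ell\notin\mathbb Z$ for all integers $3\le n\le r_*$. Since $\sqrt{n^2-4}$ is irrational and $\omega_\ell-\ell\to0$, equidistribution shows that good integers have density one.

We choose the $\ell_j$ inductively, requiring also that $\Sigma_-\ne0$ whenever $\alpha\ne0$. We claim that every sufficiently large good $\ell_J$ works. Only vectors with $\alpha_J\ne0$ need checking. For these, (a) and $\Sigma_-\ne0$ are clear.

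Suppose first that $\alpha_J$ is the only nonzero entry. In (b) we get $\alpha_J=1$ and $h=\ell_J$. In (c), write $Y=tX_J$ and $Y'=t'X_J$. Then $t+t'=\alpha_J=1/t+1/t'$. Hence $tt'=1$, $\alpha_J\ge2$, and
$$|h-h'|=\sqrt{\alpha_J^2-4}\;\nu_J .$$
Since $\ell_J$ is good, $\alpha_J=2$, and so $h=\ell_J$.

Otherwise $\Sigma_\pm=\Sigma'_\pm+\alpha_JX_J^{\pm1}$, where $\Sigma'_\pm$ do not depend on $\ell_J$ and $\Sigma'_-\ne0$. Then $|\Sigma_+\Sigma_-|\to\infty$ as $\ell_J\to\infty$, which excludes the hypothesis of (b).

Suppose that the hypothesis of (c) holds for a fixed $\alpha$ along a sequence $\ell_J\to\infty$, with $Y\ge Y'$. Then $\alpha_J>0$, $Y\to\infty$, and $1/Y'\to\Sigma'_-$. So $\Sigma_-'>0$, and $Y'=1/\Sigma'_-$ eventually. It follows that $Y=X_J/\alpha_J$, and
$$X_J/\alpha_J+1/\Sigma'_-=\Sigma'_++\alpha_JX_J .$$
This forces $\alpha_J=1$, so $h=\ell_J$ eventually. ∎

### The direction of the high modes

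For $\beta\in(0,1)$ put $\beta'=\sqrt{1-\beta^2}$, $v=(\beta,\beta')$ and
$$E(k)=\omega_k-v\cdot k>0,\qquad E_j=E(\ell_j)=\nu_j-\beta\ell_j .$$
This is the light-front energy of relativistic kinematics. The divisor of a monomial with zero momentum equals $\sum\sigma_iE(k_i)$. We write $\alpha\cdot E=\sum\alpha_jE_j$.

We fix $\beta$ with the following two properties.

**(G1)** If $\alpha\in\mathbb Q^J$, $\sigma\in\{0,\pm1\}$, $h\in\mathbb Z$ and $\alpha\cdot E+\sigma E(h)=0$, then $\alpha\cdot\ell+\sigma h=0$ and $\alpha\cdot\nu+\sigma\omega_h=0$.

**(G2)** If $c_1,\dots,c_J$ are real algebraic numbers, at least two of them nonzero, then $(\sum c_j\sqrt{E_j})^2$ is not a rational linear combination of the $E_j$.

These conditions exclude only countably many $\beta$. Indeed, (G1) holds outside the field generated by the numbers $\omega_h$.

For (G2), by analyticity it suffices to show that $(\sum c_j\sqrt{E_j})^2$ is not an affine function of $\beta$. The branch points $\nu_j/\ell_j$ are distinct. Let $\beta_*=\nu_i/\ell_i$ be the smallest one with $c_i\ne0$, and put $\psi=\sum_{j\ne i}c_j\sqrt{E_j}$. The function $\psi$ is analytic at $\beta_*$. If the square were affine, then $\sqrt{E_i}\,\psi$ would also be analytic at $\beta_*$, which forces $\psi\equiv0$. But $\psi'$ is unbounded near the first branch point of $\psi$.

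### The high modes

For a large integer $M$ put
$$N=Me_2'/\beta',\qquad\mathcal L_N=\mathbb Ze+\mathbb ZMe',\qquad\delta=N^{-\gamma}.$$
From now on constants may depend on everything fixed so far, but not on $N$. Define two additive functions on $\mathcal L_N$:
$$n(k)=\frac{k_2}{\beta'N}\in\mathbb Z,\qquad\xi(k)=\frac{\beta'k_1-\beta k_2}{\sqrt{2N}} .$$
We call $n(k)$ the *row* of $k$. Row $0$ is $\mathbb Ze$, and there $E(h)\ge(1-\beta)|h|$. Off row $0$ we have $\omega_k\ge\beta'N$. In each row the values of $\xi$ form an arithmetic progression of step $\beta'/\sqrt{2N}$.

Suppose that $n(k)$ and $\xi(k)$ stay bounded as $N\to\infty$. Then $k=n(k)Nv+O(\sqrt N)$. If $n(k)\le-1$, it follows that $E(k)\to\infty$. If $n(k)\ge1$, then
$$\omega_k=n(k)N+O(\sqrt N),\qquad E(k)=\frac{m+2N\xi(k)^2}{\omega_k+v\cdot k}=\frac{\xi(k)^2}{n(k)}+O(N^{-1/2}). \tag{5}$$
So high modes behave like Newtonian particles of mass $n$ and velocity $\xi/n$. We will use the identity
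$$nV^2+n'V'^2-\frac{(nV+n'V')^2}{n+n'}=\frac{nn'}{n+n'}(V-V')^2, \tag{6}$$
valid whenever $n+n'\ne0$.

Let $Q$ be the $J\times J$ matrix defined by
$$(QI)_j=\frac{3\lambda}{2\nu_j}\Big(2\sum_iI_i-I_j\Big).$$
It is invertible, since the map in parentheses has eigenvalues $2J-1$ and $-1$.

Choose $q_0$ in row $4$ with $\xi(q_0)=O(N^{-1/2})$. For $j=1,\dots,J$, choose $p_j$ in row $1$ and define $q_j$ so that
$$\xi(p_j)=\frac{\xi(q_{j-1})}{n_{j-1}}+\Big(\frac{n_j}{n_{j-1}}\big(E_j+\delta^2(Q\theta)_j\big)\Big)^{1/2}+O(N^{-1/2}),\qquad q_j=q_{j-1}+p_j-\ell_j .$$
Then $q_j$ lies in row $n_j$. By (5) and (6),
$$\omega_{q_{j-1}}+\omega_{p_j}-\omega_{q_j}-\nu_j=\delta^2(Q\theta)_j+O(N^{-1/2}). \tag{7}$$

Let $\Lambda=\{q_0,\dots,q_J,p_1,\dots,p_J\}$, and call $\{q_{j-1},p_j,q_j\}$ the $j$-th *triad*. For $A\in\Lambda$ let $n_A=n(A)$ and $V_A=\lim_{N\to\infty}\xi(A)/n_A$. With $d_j=(n_jE_j/n_{j-1})^{1/2}$ we have
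$$V_{q_j}=\sum_{i\le j}\frac{d_i}{n_i},\qquad V_{p_j}=V_{q_{j-1}}+d_j . \tag{8}$$

Suppose that $A$ and $B$ lie in no common triad, and have indices $i<j$. Then $V_B-V_A$ involves $d_j$. It also involves $d_{j-1}$, because either $j\ge i+2$, or $j=i+1$ and $A=p_i$. By (G2),
$$(V_A-V_B)^2\notin\operatorname{span}_{\mathbb Q}\{E_1,\dots,E_J\}\quad\text{if $A,B$ lie in no common triad.} \tag{9}$$
In particular the $V_{p_j}$ are distinct, and $\Lambda$ has $2J+1$ elements for large $N$.

## 5. The near resonances

Split a sequence supported in $\mathcal L_N$ as $z=b+y+w$. Here $b$ is supported in $S$, $y$ in $\Lambda$, and $w$ in the rest. Write $b_j=z_{\ell_j}$ and $I_j=|b_j|^2$. Below, $I^\mu$ is a monomial in the $I_j$, and $\mathfrak b$ is a monomial in $b,\bar b$.

**Lemma 5.** *There is $\kappa>0$ such that the following holds for all large $N$. Consider a monomial with indices in $\mathcal L_N$, zero momentum, even degree at most $r$, and divisor of modulus at most $\kappa$. Up to conjugation, it has one of these types:*

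1. *$I^\mu$ or $I^\mu|y_A|^2$;*
2. *$I^\mu\,y_{q_{j-1}}y_{p_j}\bar y_{q_j}\bar b_j$;*
3. *$\mathfrak b\,w_k\bar w_{k'}$;*
4. *$\mathfrak b\,y_Aw_k^\pm w_{k'}^\pm$, with $k$ and $k'$ off row $0$;*
5. *$\mathfrak b\,w_k^\pm w_{k'}^\pm w_{k''}^\pm$;*
6. *a monomial with at least four factors from $y,\bar y,w,\bar w$.*

*Proof.* If not, there is a sequence $N\to\infty$ with monomials outside the list whose divisors tend to zero. Pass to a subsequence along which the degree, the signs, the $b$-factors and the labels of the $y$-factors are constant. The $b$-factors carry momentum $\alpha\cdot\ell$ and frequency $\alpha\cdot\nu$, for a fixed $\alpha$ with $|\alpha|_1\le r$. There are at most three other factors.

**No other factor.** Lemma 4(a) gives $\alpha=0$. This is type 1.

**One other factor.** Its index is $\pm\alpha\cdot\ell$. The divisor is then independent of $N$, so it vanishes. By Lemma 4(b) the index lies in $S$, a contradiction.

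**Two $w$-factors.** Opposite signs give type 3. If the signs are equal, both indices are bounded because the divisor is. They therefore lie in row $0$ and are constant along a subsequence. The divisor vanishes, which contradicts Lemma 4(c).

**Two factors $y_Az_k^\sigma$.** If $\sigma=+$, the divisor tends to infinity. If $\sigma=-$, then $k=A+\alpha\cdot\ell$, and by (5) the divisor tends to $\alpha\cdot E$. By (G1) and Lemma 4(a), $\alpha=0$. This is type 1.

**Three factors $y_Ay_B^\sigma z_k^{\sigma'}$.** After conjugating and relabelling we may assume $n_A+\sigma n_B\ge0$.

Suppose that $n_A+\sigma n_B=0$. Then $\sigma=-$ and $k$ is in row $0$. If $A=B$, the two $y$-factors cancel in the momentum and the divisor, and the one-factor case applies. If $A\ne B$, both lie in row $1$, and $|\xi(k)|\to|V_A-V_B|\ne0$. Then $E(k)\to\infty$, while the other terms of the divisor stay bounded.

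Suppose that $n_A+\sigma n_B\ge1$. If $\sigma'=+$, then $k$ lies in a negative row and again $E(k)\to\infty$. So $\sigma'=-$. By (5) and (6),
$$\frac{\sigma n_An_B}{n_A+\sigma n_B}(V_A-V_B)^2+\alpha\cdot E=0 . \tag{10}$$
If $A=B$, this gives $\alpha=0$. That is impossible, since the number of $b$-factors is odd. By (9), $A$ and $B$ are therefore distinct members of one triad, say the $j$-th. Put $n=n_{j-1}$. By (8), the first term of (10) equals $cE_j$, with $c$ as follows.

| $(A,B)$ | $\sigma=+$ | $\sigma=-$ |
|---|---|---|
| $(q_{j-1},p_j)$ | $1$ | $-\frac{n+1}{n-1}$ |
| $(q_j,p_j)$ | $\frac n{n+2}$ | $-1$ |
| $(q_j,q_{j-1})$ | $\frac1{2n+1}$ | $-1$ |

By (G1), $c\ell_j+\alpha\cdot\ell=0$. We have $|c|<2$, and the denominator of $c$ is at most $2J+7$. After clearing it, Lemma 4(a) gives $\alpha_j=-c$ and $\alpha_i=0$ for $i\ne j$. Since $n\ge4$, the only integers in the table are the entries $\pm1$. For these, momentum conservation shows that $k$ is the third member of the triad. This is type 2.

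**Three factors $y_Aw_h^\sigma w_k^{\sigma'}$, with $h$ in row $0$.** If $\sigma'=+$, momentum conservation gives $\omega_h\le|A_1|+\omega_k+O(1)$. The divisor is then at least $\omega_A-|A_1|-O(1)$, which tends to infinity because $\beta<1$.

If $\sigma'=-$, then $k=A+te$ with $t=\sigma h+\alpha\cdot\ell$. Within distance $N$ of $A$ along its row, $|\partial_{k_1}\omega|\le1-c_0$ for a constant $c_0>0$. Hence
$$|\omega_k-\omega_A|\le|t|-c_0\min(|t|,N).$$
Since $\omega_h\ge|t|-O(1)$, the divisor has modulus at least $c_0\min(|t|,N)-O(1)$. So $h$ is bounded, and we may assume it constant. By (5), $\sigma E(h)+\alpha\cdot E=0$. Then (G1) and Lemma 4(b) give $h\in S$, a contradiction.

The remaining monomials have type 4 or 5. ∎

Apply Lemma 2 with this $\kappa$. The map $\Phi$ does not depend on $N$. On sequences supported in $\mathcal L_N$, write $Z=Z^{(1)}+\dots+Z^{(6)}$ according to type. Each part is real, and
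$$Z^{(1)}=Z_0(I)+\sum_{A\in\Lambda}Z_A(I)|y_A|^2,\qquad Z^{(2)}=2\operatorname{Re}\sum_jG_j(I)\,y_{q_{j-1}}y_{p_j}\bar y_{q_j}\bar b_j .$$
The polynomials $Z_0,Z_A,G_j$ have coefficients bounded uniformly in $N$. Also $Z_0$ and $Z_A$ are real, and $Z_A(0)=0$. By (7) and the quartic coefficients in Section 2, for large $N$,
$$G_j(0)=3\lambda,\qquad Z_0(I)=\tfrac{3\lambda}4\sum_jI_j^2+3\lambda\sum_{i<j}I_iI_j+O(|I|^3).$$

### Tuning

The nonlinear frequencies are
$$\Omega_j(I)=\nu_j+\frac{\partial_jZ_0(I)}{\nu_j}=\nu_j+(QI)_j+O(|I|^2),\qquad\Omega_A(I)=\omega_A+\frac{Z_A(I)}{\omega_A}.$$
Let $D_j=\Omega_{q_{j-1}}+\Omega_{p_j}-\Omega_{q_j}-\Omega_j$. Since $\gamma<\frac14$, we have $N^{-1/2}=o(\delta^2)$. So (7) gives
$$\theta'+\delta^{-2}Q^{-1}D(\delta^2\theta')=\theta+o(1),$$
uniformly for $\theta'$ in a fixed ball around $\theta$. By Brouwer's theorem the left side, as a map of $\theta'$, has a fixed point. Hence there is $I^*$ with
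$$I^*=\delta^2(\theta+o(1)),\qquad D(I^*)=0 . \tag{11}$$
Write $\Omega^*=\Omega(I^*)$.

## 6. The dynamics

**Proposition 6.** *Let $s>2$, and suppose $\gamma r\ge8(s+1)$. Let $\varepsilon\ge N^{-s-1}$, and put*
$$\zeta=\frac{N^2\varepsilon}\delta,\qquad T=\frac{\tau_*N}{3|\lambda|\delta\varepsilon},\qquad C_J=(J+4^{2s-1})^{1/2}.$$
*If $N$ is large enough and $\zeta$ is small enough, then (1) has a smooth real solution on $[0,T]$ with $|u|\le2\delta^{1/2}$ and*
$$\|u[0]\|_s\le C\delta+3C_J\varepsilon N^s,\qquad\|u[T]\|_s\ge(J+4)^{s-1/2}\varepsilon N^s .$$

*Proof.* Constants are independent of $N$ and $\varepsilon$, and $o(1)$ refers to $N\to\infty$, $\zeta\to0$. Note that $\varepsilon=o(\delta)$, $T\le N^{s+3}$ and $\delta^{r/2}\le\varepsilon^4$.

Define $z(0)$ by
$$b_j(0)=\operatorname{sgn}(\lambda)\sqrt{I_j^*},\qquad y_{p_j}(0)=\varepsilon,\qquad y_{q_0}(0)=\varepsilon/2,$$
with all other entries zero. Let $a$ solve (2) with $a(0)=\Phi(z(0))$. This solution is smooth and is supported in $\mathcal L_N$.

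**Step 1: the solution stays small in $\ell^1$.** By Lemma 2, $\|a(0)\|_{h^2}\lesssim\delta+N^2\varepsilon\lesssim\delta$. As long as $\|a\|_{\ell^1}\le\delta^{1/2}$, the energy $H$ is comparable to $\|a\|_{h^1}^2$. Thus $\|a\|_{h^1}\lesssim\delta$. By (2),
$$\frac d{dt}\|a\|_{h^2}\lesssim\|f(u)\|_{H^1}\lesssim\delta .$$
Since $\mathcal L$ has rank two, interpolation gives, for a small fixed $\sigma>0$ and $t\le T$,
$$\|a\|_{\ell^1}\lesssim\|a\|_{h^{1+\sigma}}\lesssim\delta(1+T)^\sigma=o(\delta^{1/2}).$$
By continuity the solution exists on $[0,T]$ and satisfies $\|a\|_{\ell^1}\le\delta^{1/2}$ there. Hence $z=\Phi^{-1}(a)$ is defined on $[0,T]$, and
$$i\omega_k\dot z_k=\omega_k^2z_k+\partial_{\bar z_k}(Z+R),\qquad\|\partial_{\bar z}R\|_{\ell^1}\lesssim\varepsilon^4 . \tag{12}$$

**Step 2: the bootstrap.** Let $W=\|w\|_{h^{1/2}}$. We work on the maximal interval $[0,t_1]\subset[0,T]$ on which
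$$|b_j|\le2\delta\sqrt{\theta_j},\qquad|y_A|\le2\varepsilon,\qquad W\le\varepsilon/N . \tag{13}$$

Put $\tilde w=\sum|w_k|e^{ik\cdot x}$. On the fixed two-torus, Sobolev's inequality gives $\|\tilde w\|_{L^4}\lesssim W$. Also $\|\tilde w\|_{L^\infty}\le1$ by Step 1. So for every $k$ and every choice of signs,
$$\sum_{\pm k_1\pm\dots\pm k_l=k}|w_{k_1}|\cdots|w_{k_l}|\le\int|\tilde w|^l\lesssim W^{\min(l,4)} .$$
The sequences $b$ and $y$ have a fixed number of entries. Therefore the monomials of $Z$ with $i$ factors from $b$, $j$ from $y$ and $l$ from $w$ have absolute sum
$$O\big(\delta^i\varepsilon^jW^{\min(l,4)}\big). \tag{14}$$
A derivative in $b$ or $y$ removes one factor $\delta$ or $\varepsilon$ from this bound.

Degrees in $Z$ are even and at least four. So type 3 has at least two $b$-factors, and types 4 and 5 have at least one. For type 4, Cauchy–Schwarz and $\sum_{n(k)\ne0}|w_k|^2\lesssim W^2/N$ improve (14) to $O(\delta\varepsilon W^2/N)$.

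**Step 3: the remainder.** By (12),
$$\frac d{dt}W^2=2\operatorname{Im}\sum_k\bar w_k\,\partial_{\bar w_k}(Z+R).$$
Types 1 and 2 do not depend on $w$. Type 3 contributes nothing, because $\sum\bar w_k\partial_{\bar w_k}Z^{(3)}=Z^{(3)}$ is real. Types 4, 5, 6 and $R$ give
$$\frac d{dt}W^2\lesssim\frac{\delta\varepsilon}NW^2+\delta W^3+\varepsilon^3W\lesssim\frac{W^2}T+\varepsilon^3W .$$
Since $W(0)=0$, Gronwall's inequality yields
$$W\lesssim\varepsilon^3T\lesssim\zeta\,\varepsilon/N,\qquad\delta W^2\lesssim\delta\varepsilon^6T^2\lesssim\zeta\varepsilon^3 . \tag{15}$$

**Step 4: the low modes.** We have $\nu_j\dot I_j=2\operatorname{Im}\big(\bar b_j\partial_{\bar b_j}(Z+R)\big)$. Type 1 contributes nothing. By (14) and (15),
$$|\dot I_j|\lesssim\delta\varepsilon^3+\delta^2W^2+\varepsilon^4\lesssim\delta\varepsilon^3 .$$
Since $\delta\varepsilon^3T^2\lesssim\zeta$, all the nonlinear frequencies satisfy
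$$|\Omega(I(t))-\Omega^*|\lesssim|I(t)-I^*|\lesssim\zeta/T . \tag{16}$$
Again by (12), (14) and (15), $i\dot b_j=\Omega_j(I)b_j+O(\delta\varepsilon^2)$. Using (16) and $\delta\varepsilon^2T\lesssim\zeta\delta$, we obtain
$$b_j(t)\,e^{i\Omega_j^*t}=b_j(0)+O(\zeta\delta)=\operatorname{sgn}(\lambda)\,\delta\big(\sqrt{\theta_j}+o(1)\big). \tag{17}$$

**Step 5: the high modes.** The derivatives of $Z^{(4)}$, $Z^{(6)}$ and $R$ with respect to $\bar y_A$ are $O(\varepsilon^3)$. By (5) and (16),
$$i\dot y_A=\Omega_A^*y_A+\frac{1+o(1)}{n_AN}\,\partial_{\bar y_A}Z^{(2)}+O\Big(\frac{\zeta\varepsilon}T+\frac{\varepsilon^3}N\Big). \tag{18}$$
The last error is $o(\varepsilon/T)$, because $\varepsilon^2T/N\lesssim\varepsilon/\delta$.

Introduce the slow time $\tau=3|\lambda|\delta\varepsilon t/N$, and set
$$y_{q_j}=\varepsilon\,n_j^{-1/2}(-i)^j\,x_j(\tau)\,e^{-i\Omega^*_{q_j}t},\qquad y_{p_j}=\varepsilon\,P_j(\tau)\,e^{-i\Omega_{p_j}^*t}.$$
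By (17), $G_j(I)\bar b_j=3|\lambda|\delta(\sqrt{\theta_j}+o(1))e^{i\Omega_j^*t}$. When we substitute into (18), all oscillating factors cancel exactly, because $D(I^*)=0$. Since $\theta_j/(n_{j-1}n_j)=g_j^2$, the result is
$$x_j'=g_jP_jx_{j-1}-g_{j+1}\bar P_{j+1}x_{j+1}+o(1),\qquad P_j'=-g_j\bar x_{j-1}x_j+o(1).$$
The errors are uniform in time, the initial data are those of (4), and $\tau\le\tau_*$. By Gronwall's inequality, $(x,P)$ stays within $o(1)$ of the solution of (4). In particular $|y_A|\le(1+o(1))\varepsilon$.

Together with (15) and (17), this strictly improves every bound in (13). Hence $t_1=T$.

**Step 6: the norms.** By Step 1 and Lemma 2, $\|u[t]\|_s=(2+o(1))\|z(t)\|_{h^s}$. By (5),
$$\|z(0)\|_{h^s}\le C\delta+(1+o(1))C_J\varepsilon N^s .$$
Let $x_*>\frac12$ be the value $x_J(\tau_*)$ in Lemma 3. Then
$$\|z(T)\|_{h^s}\ge\omega_{q_J}^s|y_{q_J}(T)|=(x_*+o(1))\,n_J^{s-1/2}\varepsilon N^s .$$
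This proves the proposition. ∎

## 7. Proof of Theorem 1

Choose $J$ so large that $(J+4)^{s-1/2}\ge4KC_J$. This is possible because $C_J\sim J^{1/2}$ and $s>1$. Once $\gamma$ is chosen below, fix an even $r\ge8(s+1)/\gamma$ and put
$$\varepsilon=\frac{\rho N^{-s}}{4C_J}.$$
Proposition 6 then gives $\|u[0]\|_s\le C\delta+\frac34\rho$, $\|u[T]\|_s\ge K\rho$ and $|u|\le2N^{-\gamma/2}$. To meet its hypotheses and conclude, it suffices to arrange
$$N\to\infty,\qquad\delta/\rho\to0,\qquad\zeta=\frac{\rho N^{2-s+\gamma}}{4C_J}\to0 . \tag{19}$$
Indeed, the second condition also implies $\varepsilon\ge N^{-s-1}$ for large $N$.

**(i)** Fix $\rho$, choose $0<\gamma<\min(\frac14,s-2)$, and let $N\to\infty$. Then (19) holds.

**(ii)** Choose $0<\gamma'<\gamma<\frac14$, both so close to $\frac14$ that
$$\gamma-\gamma'<s-2,\qquad\frac{s+1+\gamma+\gamma'}{\gamma'}<4s+7 .$$
This is possible because the quotient tends to $4s+6$. The available values of $N$ form an arithmetic progression, so we can choose $N\sim\rho^{-1/\gamma'}$ as $\rho\to0$. Then (19) holds, and
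$$T\lesssim\frac N{\delta\varepsilon}\lesssim N^{s+1+\gamma+\gamma'}=o(\rho^{-4s-7}).$$
This completes the proof. ∎

The hypothesis $s>2$ is used only to make $\zeta$ small. By (16), $\zeta$ bounds the phase drift caused by the back-reaction of the high modes on the low ones. Reaching $1<s\le2$ by this method would require cancelling that drift.
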